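\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The top Fourier coefficients of Eisenstein series on reductive groups}
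\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a nilpotent element to support a Fourier coefficient of an Eisenstein series in its domain of convergence. The group is any connected reductive group over a number field, and the inducing data are arbitrary. It follows that the maximal orbits of the Eisenstein series are induced from those of the inducing data, as conjectured by Ginzburg. A Fourier coefficient attached to a maximal orbit is a finite sum, indexed by rational points of a generalized Springer fibre.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be a connected reductive group over a number field $F$, with Lie algebra $\fg$, and let $\BA$ be the ring of adeles of $F$. Let $f\in\fg$ be a nilpotent element, completed to an $\mathfrak{sl}_2$-triple $(e,h,f)$. The eigenspaces of $h$ with eigenvalue at least $2$ span the Lie algebra of a unipotent group $N$, and $f$ defines a character $\psi_f$ of $N(F)\backslash N(\BA)$. The corresponding Fourier coefficient of an automorphic form $\varphi$ is
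\begin{equation}\label{0.1}
\CF_f(\varphi)(g)=\int_{N(F)\backslash N(\BA)}\varphi(ng)\psi_f^{-1}(n)\,dn .
\end{equation}
For a space $\Pi$ of automorphic forms, let $\CO(\Pi)$ be the set of maximal elements among the geometric nilpotent orbits which contain an $f$ with $\CF_f(\Pi)\neq0$.

Let $P=MU$ be a parabolic subgroup, and let $\pi$ be an automorphic representation of $M(\BA)$, not necessarily cuspidal or square-integrable. Denote by $E(\phi,\lambda)$ the Eisenstein series attached to a vector $\phi$ of the induced representation, and by $E_\lambda(\pi)$ the space of these series. Put $X=P\backslash G$, and view a point $x\in X(F)$ as a conjugate $\fp_x$ of the Lie algebra of $P$. If $\fp_x$ contains $h$ and $f$, then their images in its Levi quotient define a Fourier coefficient on $\pi$. Let $\CR$ be the set of $x$ for which this coefficient is defined and nonzero.

\medskip
\noindent{\bf Theorem A.}\quad\textit{For every nilpotent $f$, and every $\lambda$ in the domain of convergence,}
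\begin{equation}\label{0.2}
\CF_f(E(\phi,\lambda))=\sum_{x\in\CR}\Lambda_x(\phi,\lambda),
\end{equation}
\textit{where $\Lambda_x$ is an explicit transform of the Fourier coefficient of $\pi$ attached to $x$. As functions of $\phi$, the terms are linearly independent, and $\CF_f(E_\lambda(\pi))\ne0$ if and only if $\CR$ is not empty. If $f$ lies in an orbit of $\CO(E_\lambda(\pi))$, then the sum is finite.}
\medskip

The condition on $\CR$ involves neither $\lambda$ nor any $L$-value. In the last case of the theorem, $\CR$ consists of rational points of a generalized Springer fibre. For a degenerate Eisenstein series and an even orbit, the terms of \eqref{0.2} are Euler products. We obtain an exact criterion for the top coefficient itself to be Eulerian, a property studied in \cite{GGKPS21}.

Our second theorem is stated in terms of the induction of nilpotent orbits of Lusztig and Spaltenstein \cite{LS79}.

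\medskip
\noindent{\bf Theorem B.}\quad\textit{For every $\lambda$ in the domain of convergence, $\CO(E_\lambda(\pi))$ is the set of maximal elements among the orbits $\Ind_M^G\CO$, $\CO\in\CO(\pi)$. The same holds for all $\lambda$ outside a proper analytic subset. In particular, for these $\lambda$,}
\begin{equation}\label{0.3}
\CO(\pi)=\{\CO\}\quad\Longrightarrow\quad \CO(E_\lambda(\pi))=\{\Ind_M^G\CO\}.
\end{equation}
\medskip

The rule \eqref{0.3} was conjectured by Ginzburg. See \cite{G06}, Sec.~5. It gives the formula
$$
\tfrac12\dim\Ind_M^G\CO=\tfrac12\dim\CO+\dim U
$$
for the size of an Eisenstein series, which is used when one tests a global integral against the dimension equation. For $\GL_n$, \eqref{0.3} says that the partitions of the inducing blocks are added. For $\Sp_{2n}$ and $M=\GL_d\times\Sp_{2n-2d}$, with partitions $\underline p$ and $\underline q$ on the two factors, the answer is the symplectic collapse of $2\underline p+\underline q$.

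For the regular orbit, \eqref{0.3} is the starting point of the Langlands--Shahidi method \cite{S78}. Cai proved it for degenerate Eisenstein series on $\GL_n$ \cite{C18}. Liu and Xu treated certain Eisenstein series on $\GL_n$ induced from Speh representations \cite{LX21}, whose own orbits are found in \cite{G06}, \cite{JL13}. Ginzburg and Soudry studied series on symplectic and metaplectic groups induced from one Speh representation \cite{GS22}. To our knowledge, the conjecture was open for general inducing data, even on classical groups. Its $p$-adic analogue is due to M{\oe}glin and Waldspurger \cite{MW87}. That result does not imply the global one: a local model need not come from a nonzero global coefficient, and $\CO(\pi)$ may be smaller than the wave front sets of the $p$-adic components of $\pi$.

The method comes from Ginzburg and Soudry \cite{GS21}. They unfold a Fourier coefficient of an Eisenstein series induced from a Speh representation. Each double coset produces a Fourier coefficient of the inducing representation, and the bound on its orbit eliminates the unwanted cosets. We carry this out for an arbitrary group, orbit and inducing representation. Two further ingredients replace the matrix computations of \cite{GS21}. The first compares the coefficients of $\pi$ which arise with those that define $\CO(\pi)$. It is a version of a theorem of Gomez, Gourevitch and Sahi \cite{GGS21}, and our proof uses their deformation of gradings from \cite{GGS17}. The second shows that the surviving double cosets cannot cancel. We vary the section, as one does to construct nonzero Poincar\'e series, and view the double cosets as mutually singular measures on $X(\BA)$.

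At a prescribed point outside the domain of convergence, the induced orbits are an upper bound for all values, residues and derivatives of the series. They are attained by the space of all its Laurent coefficients at that point. We do not determine the orbit of an individual residue. It can be smaller, as the constant function on $\SL_2$ shows.

The theorems are stated precisely in Sec.~1. Sec.~2 contains the comparison of Fourier coefficients. Sec.~3 and 4 deal with the identity \eqref{0.2}, and Sec.~5 with induced orbits and Theorem B. Degenerate Eisenstein series are considered in Sec.~6.

\section{Statement of the main theorems}

\noindent{\bf 1. The groups}\\

Gothic letters denote the $F$-points of Lie algebras. Fix a nondegenerate, invariant, symmetric bilinear form $\langle\ ,\ \rangle$ on $\fg$, and a nontrivial character $\psi$ of $F\backslash\BA$. For a unipotent $F$-group $N$, write $[N]=N(F)\backslash N(\BA)$, and give it volume one. An \emph{orbit} always means a nilpotent orbit over $\bar F$. Orbits are ordered by inclusion of Zariski closures.

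Fix a parabolic $F$-subgroup $P=MU$. The form is nondegenerate on $\fm$, and $\fu^\perp=\fp$. Fix a maximal compact subgroup $K$ of $G(\BA)$, in good position with respect to $P$, as in \cite{MW95}, I.1.4. The group $G$ acts on the right on $X=P\backslash G$. We have $X(F)=P(F)\backslash G(F)$, and $X(\BA)=P(\BA)\backslash G(\BA)$ is compact. For $x=P\gamma$, with $\gamma\in G(F)$, put $P_x=\gamma^{-1}P\gamma$, and let $U_x$ be its unipotent radical. For a subgroup $N$ of $G$, put $N_x=N\cap P_x$.\\

\noindent{\bf 2. Fourier coefficients}\\

Let $N=\exp\fn$ be a unipotent $F$-subgroup. The characters of $[N]$ are the functions $\psi_\xi(\exp Y)=\psi(\langle\xi,Y\rangle)$, where $\xi\in\fg$ and $\langle\xi,[\fn,\fn]\rangle=0$. For a smooth function $\varphi$ on $G(F)\backslash G(\BA)$, put
$$
\CF_{\fn,\xi}(\varphi)(g)=\int_{[N]}\varphi(ng)\psi_\xi^{-1}(n)\,dn .
$$
For a nonzero space $\Pi$ of such functions, we write $\CF_{\fn,\xi}(\Pi)\ne0$ if $\CF_{\fn,\xi}(\varphi)$ is a nonzero function for some $\varphi\in\Pi$.

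A \emph{pair} $(S,f)$ consists of two elements of $\fg$, such that $\ad S$ is diagonalizable with rational eigenvalues and $[S,f]=-2f$. Then $f$ is nilpotent. Let $\fg^S_{\geq2}$ be the sum of the eigenspaces of $\ad S$ with eigenvalue at least $2$, and put
$$
\CF_{S,f}=\CF_{\fg^S_{\ge2},f}.
$$
The pair $(h,f)$ is \emph{neutral} if it is part of an $\mathfrak{sl}_2$-triple $(e,h,f)$. We allow the zero triple. In this case we write $\CF_f=\CF_{h,f}$, as in \eqref{0.1}. We say that $\Pi$ \emph{supports} $f$ if $\CF_f(\Pi)\neq0$. Neutral pairs with the same $f$ are conjugate under $G(F)$, so this depends only on the $G(F)$-conjugacy class of $f$. The set $\CO(\Pi)$ consists of the maximal orbits among those containing a supported element. The same definitions apply to $M$.\\

\noindent{\bf 3. Eisenstein series}\\

Let $\pi$ be a nonzero, finitely generated module of automorphic forms on $M(F)\backslash M(\BA)$. Let $I(\pi)$ be the space of smooth, right $K$-finite functions $\phi$ on $U(\BA)M(F)\backslash G(\BA)$ such that, for each $k\in K$, the function
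$$
\phi^k(m)=\delta_P^{-1/2}(m)\phi(mk)
$$
lies in $\pi$. The map $\phi\mapsto\phi^1$ is onto $\pi$. For $\lambda\in\fa^*_{M,\BC}$ and $x=P\gamma\in X(F)$, put
$$
\phi_\lambda(g)=e^{\langle\lambda,H_P(g)\rangle}\phi(g),\qquad \phi_{\lambda,x}(g)=\phi_\lambda(\gamma g),
$$
$$
E(\phi,\lambda)(g)=\sum_{x\in X(F)}\phi_{\lambda,x}(g).
$$
Let $\CC$ be the set of $\lambda$ for which this series converges absolutely, and locally uniformly in $g$, for all $\phi\in I(\pi)$. It contains all $\lambda$ with sufficiently dominant real part (\cite{MW95}, II.1.5). The series continues to a meromorphic function on $\fa^*_{M,\BC}$, with values in the smooth functions on $G(F)\backslash G(\BA)$. For arbitrary automorphic data this is proved in \cite{BL24}.

Let $E_\lambda(\pi)$ be the space of the values at $\lambda$ of those $E(\phi,\cdot)$ which are holomorphic at $\lambda$. Let $\mathcal A_\lambda(\pi)$ be the span of the Taylor coefficients at $\lambda$ of all functions $q(\cdot)E(\phi,\cdot)$, where $q\neq0$ is holomorphic near $\lambda$ and the product is holomorphic near $\lambda$. This space contains all values, residues and derivatives of the series at $\lambda$.

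Fix a neutral pair $(h,f)$ in $\fg$, and put
$$
N=\exp\fg^h_{\geq2},\qquad N^+=\exp\fg^h_{\ge1}.
$$
The group $N^+$ normalizes $N$ and fixes $\psi_f$. Let $x=P\gamma\in X(F)$. If an element $Y$ lies in $\fp_x$, denote by $Y_x$ the image of $\Ad(\gamma)Y$ in $\fp/\fu=\fm$. If $h,f\in\fp_x$, then $(h_x,f_x)$ is a pair in $\fm$, well defined up to $M(F)$-conjugacy. In general it is not neutral. Define
\begin{equation}\label{1.1}
\CR=\{x\in X(F)\ |\ h,f\in\fp_x,\ \ \CF_{h_x,f_x}(\pi)\neq0\}.
\end{equation}
For $x\in X(F)$ and $\lambda\in\CC$, put
\begin{equation}\label{1.2}
\phi^\psi_{\lambda,x}(g)=\int_{[N_x]}\phi_{\lambda,x}(ng)\psi_f^{-1}(n)\,dn,
\end{equation}
\begin{equation}\label{1.3}
\Lambda_x(\phi,\lambda)(g)=\sum_{\nu\in N^+_x(F)N(F)\backslash N^+(F)}\ \int_{N_x(\BA)\backslash N(\BA)}\phi^\psi_{\lambda,x}(n\nu g)\psi_f^{-1}(n)\,dn .
\end{equation}
If $f$ is even, then $N^+=N$, and the sum in \eqref{1.3} has one term.

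\begin{thm}\label{thm 1.1}
Let $\lambda\in\CC$. For all $\phi\in I(\pi)$,
\begin{equation}\label{1.4}
\CF_f(E(\phi,\lambda))=\sum_{x\in\CR}\Lambda_x(\phi,\lambda),
\end{equation}
with absolute convergence. The maps $\phi\mapsto\Lambda_x(\phi,\lambda)$, $x\in\CR$, are linearly independent. The space $E_\lambda(\pi)$ supports $f$ if and only if $\CR\neq\emptyset$.
\end{thm}

Let $\CI(\pi)$ be the set of maximal elements of $\{\Ind_M^G\CO\ |\ \CO\in\CO(\pi)\}$.

\begin{thm}\label{thm 1.2}
\begin{enumerate}
\item For all $\lambda\in\CC$, we have $\CO(E_\lambda(\pi))=\CI(\pi)$.
\item If $f$ lies in an orbit of $\CI(\pi)$, then $\CR$ is finite, and
\begin{equation}\label{1.5}
\CR=\{x\in X(F)\ |\ f\in\fp_x,\ \ \pi\text{ supports }f_x\}.
\end{equation}
Thus, for $\lambda\in\CC$, such an $f$ is supported by $E_\lambda(\pi)$ if and only if it is $G(F)$-conjugate to an element of $f_0+\fu$, where $f_0$ is supported by $\pi$.
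\item For every $\lambda\in\fa^*_{M,\BC}$, we have $\CO(\mathcal A_\lambda(\pi))=\CI(\pi)$.
\item For all $\lambda$ outside a proper analytic subset of $\fa^*_{M,\BC}$, and hence for almost all $\lambda\in i\fa_M^*$, we have $\CO(E_\lambda(\pi))=\CI(\pi)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{thm 1.1} and parts (1), (2) of Theorem \ref{thm 1.2} hold, with the same proofs, on a finite central extension of $G(\BA)$ which splits over $G(F)$. Indeed, the adelic points of unipotent subgroups lift uniquely to such an extension (\cite{MW95}, Appendix I), and the proofs integrate over no other groups.
\end{rmk}

We will use the following description of induced orbits. See \cite{LS79}, Theorem 1.3, or \cite{CM93}, Theorem 7.1.1.

\begin{prop}\label{prop 1.4}
Let $\CO$ be an orbit of $M$. There is a unique orbit $\Ind_M^G\CO$ of $G$ which meets $\CO+\fu_{\bar F}$ in a dense open set. This intersection is a single $P(\bar F)$-orbit, and
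$$
\dim\Ind_M^G\CO=\dim\CO+2\dim U .
$$
\end{prop}

\section{Fourier coefficients attached to a maximal orbit}

In this section $\Pi$ is any nonzero space of smooth functions on $G(F)\backslash G(\BA)$. We will apply the result to $M$ and $\pi$. The following proposition is a version of the results of \cite{GGS21} on Whittaker supports. See also \cite{GGKPS22}. Those papers integrate over a larger unipotent group than our $\exp\fg^S_{\ge 2}$, so we give a proof.

\begin{prop}\label{prop 2.1}
\begin{enumerate}
\item If $\CF_{S,f}(\Pi)\ne0$ for a pair $(S,f)$, then $f$ lies in the closure of an orbit of $\CO(\Pi)$.
\item Assume that $f$ lies in an orbit of $\CO(\Pi)$, and let $(S,f)$ be a pair. Then $\CF_{S,f}(\Pi)\neq0$ if and only if $\Pi$ supports $f$.
\end{enumerate}
\end{prop}

\begin{proof}
We use two elementary facts. First, if $\gamma\in G(F)$ normalizes $\fn$, then
\begin{equation}\label{2.1}
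\CF_{\fn,\Ad(\gamma)\xi}(\varphi)(g)=\CF_{\fn,\xi}(\varphi)(\gamma^{-1}g).
\end{equation}
Second, assume that $[\fn,\fn]\subset\fn'\subset\fn$ and $\langle\xi,[\fn,\fn]\rangle=0$. The Fourier expansion along the compact abelian group $[N/N']$ gives
\begin{equation}\label{2.2}
\CF_{\fn',\xi}(\Pi)\ne0\iff\CF_{\fn,\xi'}(\Pi)\neq0\ \text{ for some }\xi'\in\xi+\fn'^{\perp}.
\end{equation}

Let $\Sigma$ be the set of $f$ such that $\CF_{S,f}(\Pi)\neq0$ for some $S$. It contains all supported elements. Let $\mathcal M$ be the set of maximal orbits among those which meet $\Sigma$. It is enough to prove (2) with $\mathcal M$ in place of $\CO(\Pi)$. Indeed, each orbit of $\mathcal M$ then contains a supported element. Hence $\mathcal M=\CO(\Pi)$, and (1) follows.

Let $f$ lie in an orbit of $\mathcal M$, and let $(S,f)$ be a pair. By the graded form of the Jacobson--Morozov theorem, there is a triple $(e,h,f)$ with $[S,e]=2e$ and $[S,h]=0$. Then $Z=S-h$ commutes with the triple, and $\ad Z$ is diagonalizable with rational eigenvalues. For real numbers $t$ and $a$, let $\fg^t_a$ be the sum of the joint eigenspaces of $(\ad h,\ad Z)$ whose eigenvalues $(i,j)$ satisfy $i+tj=a$. For each $t$ this is a grading of $\fg$, defined over $F$, and $f\in\fg^t_{-2}$. Put
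$$
T=\{t\in[0,1]\ |\ \CF_{\fg^t_{\geq2},f}(\Pi)\neq0\}.
$$
We have to show that $0\in T$ if and only if $1\in T$. We show that $T$ is open and closed in $[0,1]$.

Fix $t_0$. There are only finitely many joint eigenvalues. Hence, for $t$ close to $t_0$ and $c=1,2,-2$,
\begin{equation}\label{2.3}
\fg^{t_0}_{>c}\subset\fg^t_{>c}\subset\fg^t_{\ge c}\subset\fg^{t_0}_{\geq c}.
\end{equation}
If $t_0\in T$, apply \eqref{2.2} to $\fn'=\fg^t_{\geq2}$ and $\fn=\fg^{t_0}_{\ge2}$. It gives $t\in T$. Thus $T$ is open.

Now assume that some $t$ satisfying \eqref{2.3} lies in $T$. We will show that $t_0\in T$. Put $\fn=\fg^t_{>1}$, so that $[\fn,\fn]\subset\fg^t_{>2}$. By \eqref{2.2},
\begin{equation}\label{2.4}
\CF_{\fn,\xi}(\Pi)\neq0\quad\text{for some }\xi\in f+\fg^t_{>-2}.
\end{equation}
Let $\fs=\ker(\ad e)$. The decomposition $\fg=[\fg,f]\oplus\fs$ is compatible with all our gradings. We claim that we may take $\xi\in f+\fs^t_{>-2}$ in \eqref{2.4}.

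Suppose that the components of $\xi-f$ of degree less than $a$ lie in $\fs$, where $a>-2$. Write the component of degree $a$ as $[Y,f]+s$, with $Y\in\fg^t_{a+2}$ and $s\in\fs^t_a$. Since $a+2>0$, the element $\exp(-Y)\in G(F)$ normalizes $\fn$. Its action on $\xi$ replaces the component of degree $a$ by $s$, and does not change the components of lower degree. By \eqref{2.1}, it preserves the nonvanishing in \eqref{2.4}. Repeating this for the finitely many degrees proves the claim.

By \eqref{2.3}, we now have $\xi\in f+\fs^{t_0}_{\geq-2}$. Let $f'$ be the component of $\xi$ in $\fg^{t_0}_{-2}$. Then $f'\in f+\fs$, and $\xi-f'$ is orthogonal to $\fg^{t_0}_{\geq2}$. Also, \eqref{2.3} gives $[\fn,\fn]\subset\fg^{t_0}_{\geq2}\subset\fn$. So, by \eqref{2.2},
\begin{equation}\label{2.5}
\CF_{\fg^{t_0}_{\geq2},f'}(\Pi)\neq0 .
\end{equation}
If $f'=f$, this says that $t_0\in T$.

Suppose that $f'\neq f$. The eigenvalues of $\ad h$ on $\fs$ are nonnegative and $\fs^{t_0}_{-2}\ne0$, so $t_0$ is rational. Hence $(h+t_0Z,f')$ is a pair, and $f'\in\Sigma$ by \eqref{2.5}. Let $\mu$ be the cocharacter with $d\mu(1)=h$. The maps $z^2\Ad(\mu(z))$ preserve the Slodowy slice $f+\fs$ and every nilpotent orbit, and they contract the slice to $f$ as $z\to0$. Thus $f$ lies in the closure of the orbit of $f'$. The two orbits are different, since $[\fg,f]\cap\fs=0$ shows that $f$ is an isolated point of the intersection of its orbit with the slice. This contradicts the maximality of the orbit of $f$. Hence $T$ is closed.
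\end{proof}

\section{Analysis of the Fourier coefficient $\CF_f(E(\phi,\lambda))$}

In this section and the next one, $(h,f)$ is a neutral pair in $\fg$, and $\lambda\in\CC$. We use the notation \eqref{1.2}. Since $[N]$ is compact,
\begin{equation}\label{3.1}
\int_{[N]}\sum_{y\in X(F)}|\phi_{\lambda,y}(ng)|\,dn<\infty .
\end{equation}
Collect the points of $X(F)$ into $N(F)$-orbits, and unfold. This gives
\begin{equation}\label{3.2}
\CF_f(E(\phi,\lambda))(g)=\sum_{y\in X(F)/N(F)}\ \int_{N_y(\BA)\backslash N(\BA)}\phi^\psi_{\lambda,y}(ng)\psi_f^{-1}(n)\,dn .
\end{equation}
All rearrangements below are justified by \eqref{3.1}. We first choose representatives. Put
$$
X^h=\{x\in X(F)\ |\ h\in\fp_x\}.
$$
If $\mu$ is the cocharacter with $d\mu(1)=h$, then $X^h$ is the set of points of $X(F)$ fixed by $\mu$.

\begin{lem}\label{lem 3.1}
Each $N^+(F)$-orbit in $X(F)$ contains exactly one point of $X^h$.
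\end{lem}

\begin{proof}
Let $L$ be the centralizer of $\mu$, so that $Q=LN^+$ is a parabolic subgroup. Let $y\in X(F)$. The intersection $P_y\cap Q$ contains a maximal $F$-split torus $A$ of $G$ (\cite{BT65}, 4.18). The maximal $F$-split tori of $Q$ are conjugate under $Q(F)=L(F)N^+(F)$, and one of them contains the image of $\mu$. Hence $\nu^{-1}\mu\nu$ takes values in $A\subset P_y$, for some $\nu\in N^+(F)$. Then $x=y\nu^{-1}$ lies in $X^h$.

For uniqueness, let $y=x\nu$ with $x\in X^h$. Then $y\mu(z)=x\mu(z)^{-1}\nu\mu(z)$ tends to $x$ as $z\to\infty$. So $y$ determines $x$.
\end{proof}

For $\nu\in N^+(F)$, we have $N_{x\nu}=\nu^{-1}N_x\nu$. Conjugation by $\nu$ preserves $\psi_f$ and the measures. Therefore
\begin{equation}\label{3.3}
\phi^\psi_{\lambda,x\nu}(g)=\phi^\psi_{\lambda,x}(\nu g).
\end{equation}
The $N(F)$-orbits in $xN^+(F)$ are indexed by $N_x^+(F)N(F)\backslash N^+(F)$. By \eqref{3.3}, the sum of the corresponding terms of \eqref{3.2} is $\Lambda_x(\phi,\lambda)(g)$. Thus
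\begin{equation}\label{3.4}
\CF_f(E(\phi,\lambda))=\sum_{x\in X^h}\Lambda_x(\phi,\lambda).
\end{equation}

\begin{prop}\label{prop 3.2}
Let $x\in X^h$. There is $\phi\in I(\pi)$ with $\phi^\psi_{\lambda,x}\neq0$ if and only if $x\in\CR$.
\end{prop}

\begin{proof}
Write $x=P\gamma$. The cocharacter $\gamma\mu\gamma^{-1}$ takes values in $P$, and so it is $U(F)$-conjugate to a cocharacter of $M$. Changing $\gamma$, we may assume that $S=\Ad(\gamma)h$ lies in $\fm$. Then $S=h_x$, the spaces $\fm$ and $\fu$ are graded by $S$, and
$$
\gamma N_x\gamma^{-1}=\exp(\fm^S_{\geq2})\ltimes\exp(\fu^S_{\ge2}).
$$
Put $f'=\Ad(\gamma)f\in\fg^S_{-2}$. Then
$$
\phi^\psi_{\lambda,x}(g)=\int_{[\exp\fm^S_{\geq2}]}\int_{[\exp\fu^S_{\geq2}]}\phi_\lambda(un\gamma g)\psi^{-1}_{f'}(un)\,du\,dn .
$$
The function $\phi_\lambda$ is left $U(\BA)$-invariant. Hence the inner integral vanishes unless $f'$ is orthogonal to $\fu^S_{\geq2}$. Since $f'$ has degree $-2$, this is equivalent to $f'\in\fu^\perp=\fp$, that is, to $f\in\fp_x$.

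Assume that $f\in\fp_x$. Then $f'\in f_x+\fu$. Since $\fu$ is orthogonal to $\fm$, we have $\psi_{f'}=\psi_{f_x}$ on $\exp\fm^S_{\ge 2}$. Write $\gamma g=umk$, with $u\in U(\BA)$, $m\in M(\BA)$, $k\in K$. We get
\begin{equation}\label{3.5}
\phi^\psi_{\lambda,x}(g)=\delta_P^{1/2}(m)\,e^{\langle\lambda,H_P(m)\rangle}\,\CF_{h_x,f_x}(\phi^k)(m).
\end{equation}
The functions $\phi^k$ lie in $\pi$ and exhaust it. So \eqref{3.5} vanishes for all $\phi$ and $g$ if and only if $\CF_{h_x,f_x}(\pi)=0$.
\end{proof}

By \eqref{3.4} and Prop.~\ref{prop 3.2}, we have the identity \eqref{1.4}. In particular, if $\CR$ is empty, then $E_\lambda(\pi)$ does not support $f$.

\section{The contributions of the double cosets do not cancel}

Let $\mathcal B$ be the space of right $K$-finite continuous functions on $X(\BA)$. The group $K$ acts transitively on $X(\BA)$, so $\mathcal B$ is dense in $C(X(\BA))$, by the Peter--Weyl theorem. View $\beta\in\mathcal B$ as a left $P(\BA)$-invariant function on $G(\BA)$. For $\phi\in I(\pi)$, we have $(\beta\phi)^k=\beta(k)\phi^k$. Hence
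\begin{equation}\label{4.1}
\beta\phi\in I(\pi),\qquad(\beta\phi)_\lambda=\beta\phi_\lambda .
\end{equation}

\begin{lem}\label{lem 4.1}
Let $y,y'\in X(F)$, and let $v$ be a place of $F$. If $y$ and $y'$ lie in the same $N(F_v)$-orbit, then they lie in the same $N(F)$-orbit.
\end{lem}

\begin{proof}
The $F$-variety $\{n\in N\ |\ yn=y'\}$ is not empty. It is a torsor under the unipotent group $N_y$. In characteristic zero such a torsor has an $F$-point.
\end{proof}

\begin{prop}\label{prop 4.2}
Let $(c_x)_{x\in\CR}$ be a bounded family of complex numbers. Assume that
$$
\sum_{x\in\CR}c_x\Lambda_x(\phi,\lambda)=0,\quad\text{for all }\phi\in I(\pi).
$$
Then $c_x=0$ for all $x\in\CR$.
\end{prop}

\begin{proof}
Fix $x_0\in\CR$. By Prop.~\ref{prop 3.2}, there are $\phi\in I(\pi)$ and $g\in G(\BA)$ with
\begin{equation}\label{4.2}
\phi^\psi_{\lambda,x_0}(g)\neq0 .
\end{equation}
For $y\in X(F)$, consider the continuous injective map
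$$
\iota_y:N_y(\BA)\backslash N(\BA)\rightarrow X(\BA),\qquad\iota_y(n)=yng .
$$
Its source is $\sigma$-compact. Hence its image is a Borel set, and it takes Borel sets to Borel sets. Let $\omega_y$ be the image under $\iota_y$ of the complex measure
\begin{equation}\label{4.3}
\phi^\psi_{\lambda,y}(ng)\psi_f^{-1}(n)\,dn .
\end{equation}
By \eqref{3.1}, the sum of the total variations of the $\omega_y$, over $y\in X(F)/N(F)$, is finite. For $y\in xN^+(F)$ with $x\in\CR$, put $c_y=c_x$. For the other $y$, put $c_y=0$. Then
$$
\omega=\sum_{y\in X(F)/N(F)}c_y\,\omega_y
$$
is a finite complex Borel measure on $X(\BA)$.

Let $\beta\in\mathcal B$. The function $n\mapsto\beta(yng)$ is left $N_y(\BA)$-invariant. By \eqref{4.1}, the term of \eqref{3.2} indexed by $y$, for the vector $\beta\phi$, is therefore $\int\beta\,d\omega_y$. It follows that
$$
\int_{X(\BA)}\beta\,d\omega=\sum_{x\in\CR}c_x\Lambda_x(\beta\phi,\lambda)(g)=0 .
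$$
Since $\mathcal B$ is dense in $C(X(\BA))$, we conclude that $\omega=0$.

By Lemma \ref{lem 4.1}, the sets $yN(\BA)g$, $y\in X(F)/N(F)$, are pairwise disjoint. So the restriction of $\omega$ to $x_0N(\BA)g$ is $c_{x_0}\omega_{x_0}$, and this must be zero. For $y=x_0$, the density in \eqref{4.3} is continuous, and it is nonzero at $n=1$, by \eqref{4.2}. Hence $\omega_{x_0}\neq0$, and $c_{x_0}=0$.
\end{proof}

The proposition gives the linear independence of the $\Lambda_x$. Taking all $c_x=1$, and using \eqref{1.4}, we see that $E_\lambda(\pi)$ supports $f$ when $\CR\neq\emptyset$. This completes the proof of Theorem \ref{thm 1.1}.

\section{The set $\CR$ and its relation to induced orbits}

Write $\Ind=\Ind_M^G$. By Prop.~\ref{prop 1.4}, for an orbit $\CO$ of $M$,
\begin{equation}\label{5.1}
\overline\CO+\fu_{\bar F}\subset\overline{\Ind\,\CO}.
\end{equation}
In particular, induction preserves the order.

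\begin{lem}\label{lem 5.1}
Let $\CO$ be an orbit of $M$, and let $f\in\fg$ lie in $\Ind\,\CO\cap(\CO+\fu_{\bar F})$. Then the identity component of the centralizer $G_f$ is contained in $P$. Moreover, $h\in\fp$ for every neutral pair $(h,f)$.
\end{lem}

\begin{proof}
By Prop.~\ref{prop 1.4}, the $P$-orbit of $f$ is open in $\CO+\fu_{\bar F}$. Hence
$$
\dim(P\cap G_f)=\dim M-\dim\CO=\dim G-\dim\Ind\,\CO=\dim G_f .
$$
This proves the first assertion. The variety $\CO+\fu_{\bar F}$ is stable under multiplication by nonzero scalars. So its tangent space at $f$, which is $[\fp_{\bar F},f]$, contains $f$. Choose $h'\in\fp_{\bar F}$ with $[h',f]=-2f$. Then $h-h'$ centralizes $f$, and it lies in $\fp_{\bar F}$ by the first assertion.
\end{proof}

\begin{prop}\label{prop 5.2}
Let $(h,f)$ be a neutral pair in $\fg$, and let $x\in X(F)$.
\begin{enumerate}
\item If $x\in\CR$, then there is $\CO\in\CO(\pi)$ with $f_x\in\overline\CO$ and $f\in\overline{\Ind\,\CO}$.
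\item Let $\CO\in\CO(\pi)$. Assume that $f\in\fp_x\cap\Ind\,\CO$, and that $f_x$ lies in $\CO$ and is supported by $\pi$. Then $x\in\CR$.
\end{enumerate}
\end{prop}

\begin{proof}
If $x\in\CR$, then $\CF_{h_x,f_x}(\pi)\neq0$. By Prop.~\ref{prop 2.1}(1), applied to $M$, we have $f_x\in\overline\CO$ for some $\CO\in\CO(\pi)$. The element $f$ is conjugate to an element of $f_x+\fu$, so (1) follows from \eqref{5.1}.

In (2), write $x=P\gamma$, and apply Lemma \ref{lem 5.1} to $\Ad(\gamma)f$. We get $h\in\fp_x$. By Prop.~\ref{prop 2.1}(2), applied to the pair $(h_x,f_x)$ in $\fm$, we have $\CF_{h_x,f_x}(\pi)\neq0$.
\end{proof}

We now prove the four parts of Theorem \ref{thm 1.2}.

\medskip
(1) Let $\lambda\in\CC$. By Theorem \ref{thm 1.1} and Prop.~\ref{prop 5.2}(1), every element supported by $E_\lambda(\pi)$ lies in the closure of an orbit $\Ind\,\CO$, with $\CO\in\CO(\pi)$.

Conversely, let $\CO\in\CO(\pi)$, and choose $f_0\in\CO\cap\fm$ supported by $\pi$. The set $\Ind\,\CO\cap(\CO+\fu_{\bar F})$ is open in $\CO+\fu_{\bar F}$, nonempty and $M(\bar F)$-stable. So it meets the affine space $f_0+\fu_{\bar F}$ in a nonempty open set. Since $F$ is infinite, this open set contains a point $f\in f_0+\fu$. By Prop.~\ref{prop 5.2}(2), the base point of $X(F)$ lies in the set $\CR$ attached to $f$. By Theorem \ref{thm 1.1}, $E_\lambda(\pi)$ supports $f$. Thus each orbit $\Ind\,\CO$ contains a supported element, and $\CO(E_\lambda(\pi))=\CI(\pi)$.

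\medskip
(2) Let the orbit $\CO_f$ of $f$ belong to $\CI(\pi)$, and let $x$ lie in either side of \eqref{1.5}. Denote by $\CO_x$ the orbit of $f_x$ under $M$. In both cases there is $\CO\in\CO(\pi)$ with $\CO_x\le\CO$. By \eqref{5.1},
$$
\CO_f\leq\Ind\,\CO_x\leq\Ind\,\CO .
$$
By the maximality of $\CO_f$, these three orbits are equal. The dimension formula of Prop.~\ref{prop 1.4} then gives $\CO_x=\CO$. Thus
\begin{equation}\label{5.2}
f_x\in\CO,\qquad\CO\in\CO(\pi),\qquad\Ind\,\CO=\CO_f .
\end{equation}
If $x\in\CR$, then $\pi$ supports $f_x$, by Prop.~\ref{prop 2.1}(2). If $x$ lies in the right hand side of \eqref{1.5}, then $x\in\CR$, by Prop.~\ref{prop 5.2}(2). This proves \eqref{1.5}.

Fix $\CO$ as in \eqref{5.2}. The points $P\gamma\in X(\bar F)$ with $\Ad(\gamma)f\in\CO+\fu_{\bar F}$ form the generalized Springer fibre of $f$. Since $\CO_f\cap(\CO+\fu_{\bar F})$ is a single $P(\bar F)$-orbit, the group $G_f$ acts transitively on this fibre. By Lemma \ref{lem 5.1}, its identity component acts trivially. So the fibre is finite. There are finitely many $\CO$, and hence $\CR$ is finite.

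\medskip
(3) The group $[N]$ is compact, so $\CF_f$ commutes with meromorphic continuation and with taking Taylor coefficients. Therefore $\CF_f$ vanishes on $\mathcal A_\lambda(\pi)$ if and only if all the meromorphic functions
\begin{equation}\label{5.3}
\lambda'\mapsto\CF_f(E(\phi,\lambda'))(g),\qquad\phi\in I(\pi),\ g\in G(\BA),
\end{equation}
vanish identically. The set $\CC$ has nonempty interior. So, by Theorem \ref{thm 1.1}, this happens if and only if $\CR=\emptyset$. Hence $\mathcal A_\lambda(\pi)$ supports the same elements as $E_{\lambda'}(\pi)$, for $\lambda'\in\CC$, and (3) follows from (1).

\medskip
(4) We have $E_\lambda(\pi)\subset\mathcal A_\lambda(\pi)$. By (3), every element supported by $E_\lambda(\pi)$ lies in the closure of an orbit of $\CI(\pi)$. For each of the finitely many orbits of $\CI(\pi)$, choose $f$ in it, and $\phi$, $g$, such that the function \eqref{5.3} is not identically zero. Remove the zeros of these functions and the poles of the corresponding $E(\phi,\cdot)$. For the remaining $\lambda$, every orbit of $\CI(\pi)$ contains an element supported by $E_\lambda(\pi)$. Finally, a proper analytic subset of $\fa^*_{M,\BC}$ meets $i\fa_M^*$ in a set of measure zero.

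\medskip
This completes the proof of Theorem \ref{thm 1.2}, and with it the proofs of Theorems A and B.

Part (3) contains the following bound. It applies to every residual representation, in terms of the global orbits of its cuspidal data.

\begin{cor}\label{cor 5.3}
Let $\varphi$ be a value, an iterated residue or a derivative of an Eisenstein series induced from $\pi$, at any point. If $\CF_f(\varphi)\neq0$, then $f\in\overline{\Ind_M^G\CO}$ for some $\CO\in\CO(\pi)$.
\end{cor}

\section{Application to degenerate Eisenstein series}

Let $\pi=\chi$ be a character of $M(F)\backslash M(\BA)$. For a pair $(S,f_0)$ in $\fm$ arising from a cocharacter, the adelic points of $\exp\fm^S_{\geq2}$ lie in the commutator subgroup of $M(\BA)$. So $\chi$ is trivial on them, and $\CF_{S,f_0}(\chi)\neq0$ if and only if $f_0=0$. Thus $\CO(\chi)=\{0\}$, the set $\CI(\chi)$ consists of the Richardson orbit of $P$, and
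\begin{equation}\label{6.1}
\CR=\{x\in X^h\ |\ f\in\fu_x\}.
\end{equation}

\begin{thm}\label{thm 6.1}
Let $\lambda\in\CC$.
\begin{enumerate}
\item The elements supported by $E_\lambda(\chi)$ are exactly the $G(F)$-conjugates of the elements of $\fu$.
\item Assume that $f$ is even and lies in the Richardson orbit of $P$. Let $d$ be the number of $x\in X(F)$ with $f\in\fu_x$. Then the linear form $\phi\mapsto\CF_f(E(\phi,\lambda))(1)$ is a sum of $d$ factorizable linear forms, and it is not a sum of fewer. In particular, it is nonzero and Eulerian if and only if $d=1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Theorem \ref{thm 1.1} and \eqref{6.1}, a supported element is conjugate into $\fu$. Conversely, assume that $f\in\fu_y$, for some $y\in X(F)$. The subvariety of $X$ defined by this condition is closed. It is stable under $\mu$, since $\Ad(\mu(z))f=z^{-2}f$. So it contains the limit of $y\mu(z)$ as $z\to\infty$. By the proof of Lemma \ref{lem 3.1}, this limit lies in $X^h$. Hence $\CR\neq\emptyset$.

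(2) By \eqref{1.5}, the set $\CR$ has $d$ elements. For $x=P\gamma\in\CR$, we have $\phi^\psi_{\lambda,x}=\phi_{\lambda,x}$. Since $N^+=N$, formula \eqref{1.3} gives, for decomposable $\phi=\otimes_v\phi_v$,
$$
\Lambda_x(\phi,\lambda)(1)=\prod_v\int_{N_x(F_v)\backslash N(F_v)}\phi_{v,\lambda}(\gamma n)\psi_{f,v}^{-1}(n)\,dn ,
$$
with absolute convergence. By \eqref{1.4}, our linear form is the sum of these $d$ Euler products.

Fix a place $v$. Write the product as $\ell_{x,v}\otimes\ell^v_x$, separating $v$ from the other places. By Lemmas \ref{lem 3.1} and \ref{lem 4.1}, the points of $\CR$ lie in different $N(F_w)$-orbits, for every place $w$. The argument of Prop.~\ref{prop 4.2} therefore applies on $X(F_v)$, and on the product of the $X(F_w)$, $w\neq v$. It shows that the $\ell_{x,v}$ are linearly independent, and so are the $\ell_x^v$. Hence the tensor $\sum_{x\in\CR}\ell_{x,v}\otimes\ell_x^v$ has rank $d$.
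\end{proof}

For example, let $f$ be even, and let $P$ be the parabolic subgroup with Lie algebra $\fg^h_{\geq0}$. Then $G_f\subset P$, so the Springer fibre is one point. Hence $d=1$, and the top coefficient is Eulerian for every rational element of the orbit of $f$.

For $G=\Sp_4$, both maximal parabolic subgroups have Richardson orbit $(2,2)$. Its rational elements correspond to nondegenerate binary quadratic forms. For the Siegel parabolic subgroup, $d=1$ for every form. For the other one, $d$ is the number of rational isotropic lines of the form. So the coefficient is a sum of two Euler products when the form is split, and it vanishes otherwise.

\end{document}
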